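# STABILITY FOR THE COMPLEX MONGE-AMPÈRE EQUATION AND THE LIMIT OF DEGENERATING CALABI-YAU METRICS

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rescaled Ricci-flat metrics of a collapsing polarized degeneration of Calabi-Yau manifolds are shown to converge in the measured Gromov-Hausdorff sense, without passing to a subsequence. For a maximal degeneration the limit is homeomorphic to the essential skeleton, as conjectured by Kontsevich and Soibelman. It is a non-collapsed RCD$(0,n)$ space, and its metric is almost everywhere the Hessian metric of the non-Archimedean Calabi-Yau potential.

## 1 Introduction

A stability estimate for the complex Monge-Ampère equation bounds the change in the solution by the change in the volume form. Such estimates go back to Kołodziej [K]. Guo, Phong and Tong [GPT] made them uniform under degenerations of the background metric, with geometric applications in mind. In such applications one ultimately wants the limit of the metrics, and not only of their potentials. The best known instance is the conjecture of Kontsevich-Soibelman [KS] and Gross-Wilson [GW]: the rescaled Ricci-flat metrics of a maximal degeneration of Calabi-Yau manifolds should converge to a space of half the dimension, carrying a real Monge-Ampère metric. According to [KS], this space should be the essential skeleton, a simplicial complex defined by algebraic geometry.

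Global limits have been identified for abelian varieties, K3 surfaces and certain hyperkähler families [GW, GTZ, TZ, OO], and for some degenerations with one-dimensional skeleton [SZ]. In general, Li and Tosatti [LT] proved the diameter bound, and Li [L3, L4] proved that the potentials are bounded and converge. The metrics have been studied on a region of almost full measure in [L1, L2, HJMM], and more recently in [L5, BL]. Results on that region do not say how its pieces are glued together in the limit, or whether parts of the skeleton are contracted.

The purpose of this paper is to prove that the limit exists, and that in the maximal case it is the skeleton. Existence comes from a stability estimate which is uniform and accurate to first order. Its linear term is the Green operator, which determines the distance. For the identification, we use the isoperimetric inequality on algebraic curves to show that the collapse is Lagrangian in a weak sense. This forces limits of plurisubharmonic functions to be Hölder continuous, and these limits separate the points of the skeleton.

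## 2 Statement of the main results

Let $\mathcal X\to\mathbb D$ be the restriction to a disc, with coordinate $t$, of a projective family over a smooth algebraic curve. The fibers $X_t$, $t\neq0$, are connected manifolds of dimension $n\ge2$ with trivial canonical bundle, polarized by $L$. A finite base change, or replacing $L$ by a power, only rescales the metrics below. By semistable reduction [KKMS] we may therefore assume that:

- $\mathcal X$ is smooth, and $X_0=\sum_{i\in I}E_i$ is reduced with simple normal crossings;
- each $E_{I'}=\bigcap_{i\in I'}E_i$ is connected or empty;
- $L=\mathcal O(1)$ for an embedding $\mathcal X\subset\mathbb P^N\times\mathbb D$.

The dual complex is
$$\mathcal D=\Big\{x\in\mathbb R^I:\ x^i\ge0,\ \sum x^i=1,\ E_{\operatorname{supp}x}\ne\emptyset\Big\}.$$
Let $\Omega$ be a section of $K_{\mathcal X/\mathbb D}$ with divisor $\sum a_iE_i$, where $\min a_i=0$. The *essential skeleton* $\mathrm{Sk}$ is the subcomplex spanned by the vertices with $a_i=0$. We assume that $m=\dim\mathrm{Sk}\geq1$. The degeneration is *maximal* if $m=n$.

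Set
$$\epsilon=\frac1{\log|t|^{-2}},\qquad\theta_t=\epsilon\,\omega_{FS}|_{X_t},\qquad V_t=\int_{X_t}\theta_t^n,\qquad \mu_t=\frac{|\Omega_t|^2}{\int_{X_t}|\Omega_t|^2},$$
where $\omega_{FS}\in2\pi c_1(\mathcal O(1))$. Write $\mathrm{MA}_t(v)=V_t^{-1}(\theta_t+i\partial\bar\partial v)^n$. Yau's Ricci-flat metric is
$$\omega_t=\theta_t+i\partial\bar\partial u_t,\qquad \mathrm{MA}_t(u_t)=\mu_t,\qquad\int u_t\,d\mu_t=0.$$
Let $\mu_0$ be the limiting measure on $\mathrm{Sk}$ of Boucksom-Jonsson. Let $\phi$ be the non-Archimedean Calabi-Yau potential of Boucksom-Favre-Jonsson, normalized by $\int\phi\,d\mu_0=0$. Both are recalled in Section 3. On each $m$-dimensional face, $\mu_0$ is a multiple of Lebesgue measure and $\phi$ is convex.

**Theorem 1.** *There is a pseudo-distance $\mathsf d$ on $\mathrm{Sk}$, with $\mathsf d(x,y)\le C|x-y|^{1/2}$, such that*
$$(X_t,\omega_t,\mu_t)\longrightarrow(\mathrm{Sk}/\{\mathsf d=0\},\mathsf d,\mu_0)\qquad\text{as }t\to0$$
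*in the measured Gromov-Hausdorff sense.*

**Theorem 2.** *Assume that the degeneration is maximal.*

(a) *For every $\alpha\in(0,1)$ we have $|x-y|\le C_\alpha\,\mathsf d(x,y)^\alpha$. Thus $\mathsf d$ is a distance, and the limit is bi-Hölder homeomorphic to $\mathrm{Sk}$.*

(b) *$(\mathrm{Sk},\mathsf d,\mu_0)$ is an $\mathrm{RCD}(0,n)$ space, and $\mu_0$ is a constant multiple of its Hausdorff measure $\mathcal H^n$.*

(c) *Let $x^1,\dots,x^n$ be the coordinates on an open $n$-dimensional face. Their gradients with respect to $\mathsf d$ satisfy*
$$\big(\langle\nabla x^a,\nabla x^b\rangle\big)^{-1}=\tfrac12D^2\phi,\qquad\det D^2\phi=\mathrm{const}>0$$
*almost everywhere on the face, where $D^2\phi$ is the Alexandrov Hessian.*

To our knowledge, both the convergence and the homeomorphism were previously known only for special families. We assume no comparison property for $\phi$, and we do not use the results on the generic region mentioned above.

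The conjecture of [KS] also predicts that the affine structure and the metric are smooth outside a closed set of codimension two, and that the limit is a sphere for simply connected fibers with holonomy $SU(n)$. These two assertions are not proved here.

## 3 Proof of Theorem 1

Throughout, $|t|$ is small and constants are independent of $t$. Gradients, the Riemannian Laplacian $\Delta$ and norms are taken with respect to $\omega_t$ and $\mu_t$.

Let $S_i$ be the canonical section of $\mathcal O(E_i)$, with a fixed Hermitian metric, and put
$$x_t=(x^i_t)_{i\in I}:X_t\to\mathbb R^I,\qquad x^i_t=-\epsilon\log|S_i|^2.$$
The image lies within $C\epsilon$ of $\mathcal D$, and $\pm i\partial\bar\partial x^i_t\le C\theta_t$. Since $\int\operatorname{tr}_{\omega_t}\theta_t\,d\mu_t=n$, it follows that
$$\|x_t^i\|_{L^\infty}+\|\Delta x^i_t\|_{L^1}+\|\nabla x^i_t\|_{L^2}\le C.\tag{3.1}$$

We shall use the following known results.

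**(A1)** [LT] We have $C^{-1}\le\operatorname{diam}(X_t,\omega_t)\le C$.

**(A2)** [L3] There is $c>0$ with $\int e^{c(\sup v-v)}d\mu_t\le C$ for all $\theta_t$-psh $v$. By Kołodziej's estimate, in the uniform form of [DGG], a Kähler potential with $\mathrm{MA}_t(v)\le2\mu_t$ has $\operatorname{osc}v\le C$.

**(A3)** The Berkovich space $X^{an}$ of the family over $\mathbb C((t))$ contains $\mathcal D$ and has a retraction $p$ onto it. A vertical $\mathbb Q$-divisor $\Gamma$ on a smooth blow-up of $\mathcal X$ along $X_0$ defines a *model function* $v$ on $X^{an}$. It also defines functions $v_t=-\epsilon\log|S_\Gamma|^2$ on $X_t$. The divisors $E_i$ give the coordinates of $p$ and the functions $x_t^i$.

Measures $\rho_t$ on $X_t$ *converge* to a measure $\rho$ on $X^{an}$ if
$$\int\Psi(v^1_t,\dots,v^k_t)\,d\rho_t\to\int\Psi(v^1,\dots,v^k)\,d\rho$$
for all model functions $v^a$ and all continuous $\Psi$. By [BJ], $\int|\Omega_t|^2\sim c\,\epsilon^{-m}$ and $\mu_t\to\mu_0$. The measure $\mu_0$ is a positive combination of the Lebesgue measures of the $m$-dimensional faces of $\mathrm{Sk}$. Its support is $\mathrm{Sk}$, which has pure dimension [NX].

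**(A4)** Call $v$ *ample* if $L+\Gamma$ is relatively ample. We then choose the metric on $\mathcal O(\Gamma)$ so that $\theta_t+i\partial\bar\partial v_t>0$. The measures $V_t^{-1}(\theta_t+i\partial\bar\partial v_t)^a\wedge\theta_t^{n-a}$ are restrictions of fixed smooth forms on the blow-up. Hence they converge to their non-Archimedean counterparts, which are given by intersection numbers.

By [BFJ], every probability measure on $\mathcal D$ is the Monge-Ampère measure of a continuous psh potential on $X^{an}$, unique up to a constant. This potential is a uniform limit of ample model functions, whose Monge-Ampère measures converge weakly to the given measure. Ample model functions are convex and piecewise affine on each face. The potential of $\mu_0$ is $\phi$.

**(A5)** We use the standard analysis of manifolds with $\mathrm{Ric}\ge0$ [SY, S], and the cut-off functions with bounded gradient and Laplacian of [CC]. By (A1), the heat kernel with respect to $\mu_t$ is at most $Cs^{-n}$ at times $s\le1$, and the spectral gap is bounded below. Hence $G_t=(-\Delta)^{-1}$ is uniformly bounded on the functions in $L^1$ of mean zero.

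**(A6)** [CC, GMS, AH] Every sequence $t_j\to0$ has a subsequence along which $X_j=(X_{t_j},\omega_{t_j},\mu_{t_j})$ converges to an RCD$(0,2n)$ space $(Z,\mathsf d,\mathfrak m)$. Sequences bounded in $W^{1,2}$ have subsequences converging strongly in $L^2$. Eigenfunctions converge, as do heat flows and resolvents of strongly convergent data. For these functions, inner products of gradients converge strongly in $L^1$. The statements on resolvents also hold for pointed limits.

The first step is the stability estimate. Let
$$\mathcal E_t(v)=\frac1{(n+1)V_t}\sum_{a=0}^n\int v\,(\theta_t+i\partial\bar\partial v)^a\wedge\theta_t^{n-a}$$
be the Monge-Ampère energy. It is concave on Kähler potentials, with derivative $\mathrm{MA}_t(v)$.

**Lemma 1.** *Let $\chi$ be smooth on $X_t$, with $|\chi|\le2$ and mean zero. For $|\lambda|\le1/4$, let $w_\lambda$ be the solution of mean zero of $\mathrm{MA}_t(u_t+w_\lambda)=(1+\lambda\chi)\mu_t$. Then*
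$$\|w_\lambda+2\lambda G_t\chi\|_{L^1}\le C\lambda^2.$$
*Moreover, $e_t(\lambda)=\max_v\big(\mathcal E_t(v)-\int v(1+\lambda\chi)d\mu_t\big)$ satisfies, uniformly in $t$,*
$$e_t(\lambda)=e_t(0)-\lambda\int u_t\chi\,d\mu_t+\lambda^2\int\chi\,G_t\chi\,d\mu_t+O(|\lambda|^3).\tag{3.2}$$

*Proof.* The arithmetic-geometric mean inequality gives
$$n+\tfrac12\Delta w_\lambda\ge n(1+\lambda\chi)^{1/n}\ge n+\lambda\chi-C\lambda^2.$$
So $\frac12\Delta w_\lambda-\lambda\chi$ has mean zero and is at least $-C\lambda^2$. Its $L^1$ norm is therefore at most $2C\lambda^2$. Applying $G_t$ gives the first estimate.

The maximum defining $e_t(\lambda)$ is attained at $u_t+w_\lambda$. Thus $e_t$ is convex, and $-\int(u_t+w_\lambda)\chi\,d\mu_t$ is a subgradient at $\lambda$. Integrating in $\lambda$ gives (3.2). ∎

The next lemma compares functions on $X_t$ with functions on the dual complex. The method of averaging in logarithmic charts comes from [L2, L3, LT].

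**Lemma 2.** *Let $f$ be smooth on $X_t$ with $i\partial f\wedge\bar\partial f\le\beta$, where $\beta$ is a smooth closed form in the class $A[\theta_t]$. Then there is $F:\mathbb R^I\to\mathbb R$ with*
$$|F(x)-F(x')|\le C_A|x-x'|^{1/2},\qquad\|f-F\circ x_t\|_{L^2}\le C_A\sqrt\epsilon.$$
*If $f$ is also $\theta_t$-psh, then $f\le F\circ x_t+C_A\sqrt\epsilon$ everywhere.*

*Proof.* Let $q\in X_0$ lie on exactly the components $E_0,\dots,E_k$. Choose rational functions $z_1,\dots,z_n$ such that $z_1,\dots,z_k$ define $E_1,\dots,E_k$ near $q$, and such that together with $z_0=t/(z_1\cdots z_k)$ they form coordinates centered at $q$. Cover $X_0$ by finitely many polydiscs in such coordinates. We take them so small that their closed doubles meet only components through their centers.

On $X_t$ use the local coordinates
$$\zeta=(\log z_1,\dots,\log z_k,z_{k+1},\dots,z_n).$$
A Hermitian metric on the relative logarithmic tangent bundle induces a metric $\gamma_t$ on $X_t$, uniformly equivalent to the flat metrics in these coordinates. We call a $\gamma_t$-ball of a fixed small radius a *box*. On a box, $x_t$ varies by $O(\epsilon)$, we have $\theta_t\le C\epsilon\gamma_t$, and the density of $\mu_t$ varies by a bounded factor.

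A coordinate curve $\{z_b=c_b:\ 1\le b\le n,\ b\neq a\}$ lies in the one-dimensional components of an intersection of $X_t$ with $n-1$ hypersurfaces of bounded degree. By Bézout's inequality, the integral of $\beta$ over it is at most $C\epsilon$. So on each such curve
$$\int|\partial f/\partial\zeta_a|^2\;i\,d\zeta_a\wedge d\bar\zeta_a\le C\epsilon.\tag{3.3}$$
Let $\tilde f(y)$ be the mean of $f$ on the box centered at $y$. By (3.3) and the Poincaré inequality, $|f-\tilde f(y)|^2$ has mean at most $C\epsilon$ on this box. Likewise, $\tilde f$ varies by $O(\sqrt\epsilon)$ over bounded $\gamma_t$-distances. Translating a box by $\ell$ in the direction $\log|z_a|$ changes the mean by at most $C\sqrt{\epsilon(1+|\ell|)}$, by (3.3) and Cauchy-Schwarz.

Two points of one chart can be joined inside it by such moves, provided we first increase the $|z_a|$ that need increasing. Hence
$$|\tilde f(y)-\tilde f(y')|\le C\big(\epsilon+|x_t(y)-x_t(y')|\big)^{1/2}\tag{3.4}$$
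for $y,y'$ in one chart.

We claim that (3.4) holds for all $y,y'$. Put $\delta=|x_t(y)-x_t(y')|$. It suffices to join $y$ to $y'$ by a chain of bounded length, with consecutive points in a common chart, along which $x_t$ varies by $O(\delta+\epsilon)$. This is clear when $\delta$ is bounded below.

For small $\delta$, let $I'=\{i:x^i_t(y)>\delta+R\epsilon\}\neq\emptyset$, where $R$ is a large constant. For $i\in I'$ we have $|S_i|^2\le e^{-R}$ at both points, so the charts containing them are centered on $E_{I'}$. Since $E_{I'}$ is connected, these charts are linked by charts whose consecutive overlaps contain points $q_l\in E_{I'}$ lying on no other component. The $q_l$ can be taken from a finite set fixed in advance.

Choose $\xi\in\mathcal D$ supported on $I'$, with $\xi^i\ge R\epsilon$ for $i\in I'$ and $|\xi-x_t(y)|\le C(\delta+\epsilon)$. In coordinates centered at $q_l$, take a point of $X_t$ with $|z_i|=|t|^{\xi^i}$ for $i\in I'$ and the other coordinates zero. It lies in the overlap if $R$ is large, and $x_t=\xi+O(\epsilon)$ there. These points form the required chain.

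Now put $F(x)=\inf_y\big(\tilde f(y)+C|x-x_t(y)|^{1/2}\big)$. By (3.4), $|F\circ x_t-\tilde f|\le C\sqrt\epsilon$. The $L^2$ bound follows by summing over a cover by boxes with bounded overlap. The last assertion is the sub-mean value inequality on a box. ∎

Lemma 2 applies to uniformly Lipschitz functions, with $\beta=C\omega_t$. It also applies to Kähler potentials with $0\le v\le C$, with $\beta=C\theta_t+\frac12i\partial\bar\partial v^2$.

The following is a version, for perturbed measures, of Li's convergence theorem [L4].

**Lemma 3.** *Let $\chi$ be smooth on $\mathbb R^I$ with $|\chi|\le1$, and let $\chi_t=\chi\circ x_t-\int\chi\circ x_t\,d\mu_t$. Then $\int\chi_t\,G_t\chi_t\,d\mu_t$ has a limit as $t\to0$, and $\int u_t\chi_t\,d\mu_t\to\int\phi\chi\,d\mu_0$.*

*Proof.* We apply Lemma 1 to $\chi_t$. Fix $\lambda$, and let $\nu$ be the limit of $\nu_t=(1+\lambda\chi_t)\mu_t$. For an ample model function $v$, (A3) and (A4) give
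$$\liminf e_t(\lambda)\ge\lim\Big(\mathcal E_t(v_t)-\int v_t\,d\nu_t\Big)=\mathcal E(v)-\int v\,d\nu.\tag{3.5}$$
Here $\mathcal E$ is the non-Archimedean energy, which is continuous for the sup norm. In the other direction, put $U=u_t+w_\lambda$. By concavity,
$$e_t(\lambda)\le\mathcal E_t(v_t)-\int v_t\,d\nu_t+\int(U-v_t)\big(\mathrm{MA}_t(v_t)-\nu_t\big).$$
The function $U$ is uniformly bounded by (A2). By Lemma 2, we can replace $U$ by $F_t\circ x_t$ in this upper bound at a cost $C\sqrt\epsilon$. The $F_t$ lie in a compact family $\mathcal K$ of continuous functions, independent of $t$ and $v$. Therefore
$$\limsup e_t(\lambda)\le\mathcal E(v)-\int v\,d\nu+\sup_{F\in\mathcal K}\int(F\circ p-v)\big(\mathrm{MA}(v)-\nu\big).$$
Let $v$ tend uniformly to the potential of $\nu$. The last term tends to zero by (A4). So $e_t(\lambda)$ has a limit $e(\lambda)$, and $e(0)=\mathcal E(\phi)$.

By (3.2), $\int\chi_tG_t\chi_t\,d\mu_t$ differs from $\big(e_t(\lambda)+e_t(-\lambda)-2e_t(0)\big)/(2\lambda^2)$ by at most $C|\lambda|$. As $\lambda$ is arbitrary, it converges.

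Letting $v\to\phi$ in (3.5) gives $e(\lambda)\ge e(0)-\lambda\int\phi\chi\,d\mu_0$ for both signs of $\lambda$. Comparison with (3.2) gives the second assertion. ∎

We can now prove Theorem 1. Let $Z$ be a limit as in (A6). By (3.1) we may assume that $x_{t_j}$ converges strongly in $L^2$ to a map $\sigma:Z\to\mathbb R^I$. By (A3), $\sigma_*\mathfrak m=\mu_0$.

A $1$-Lipschitz function $f$ on $Z$ is a uniform limit of smooth $2$-Lipschitz functions on $X_j$. Lemma 2 and the Arzelà-Ascoli theorem show that $f=F\circ\sigma$ a.e., where $F$ has uniformly bounded $C^{1/2}$ seminorm. Applying this to the distance functions from a countable dense set, we find
$$\mathsf d(z,z')\le C|\sigma(z)-\sigma(z')|^{1/2}$$
on a set of full measure. The image of this set is dense in $\mathrm{Sk}$. So the inverse of $\sigma$ extends to a $C^{1/2}$ map $\tau:\mathrm{Sk}\to Z$, and
$$\tau\circ\sigma=\mathrm{id}\ \ \mathfrak m\text{-a.e.},\qquad\sigma\circ\tau=\mathrm{id}\ \ \mu_0\text{-a.e.},\qquad\tau_*\mu_0=\mathfrak m.\tag{3.6}$$
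In particular $\tau$ is onto, and it identifies $L^2(Z,\mathfrak m)$ with $L^2(\mathrm{Sk},\mu_0)$.

By Lemma 3 and (A6), the Green operator of $Z$, viewed on $L^2(\mathrm{Sk},\mu_0)$, is independent of the subsequence. So is the heat semigroup. Its kernel $p_s(\tau x,\tau y)$ is continuous on $\mathrm{Sk}\times\mathrm{Sk}$, and is therefore also independent of the subsequence. The Li-Yau bounds pass to the limit and give
$$\mathsf d(\tau x,\tau y)^2=\lim_{s\to0}\big(-4s\log p_s(\tau x,\tau y)\big).$$
Thus all limits induce the same pseudo-distance on $\mathrm{Sk}$, and Theorem 1 follows. ∎

We record one more consequence. The function $u_t$ is bounded and $\Delta u_t\le2n$, so it is bounded in $W^{1,2}$. Lemma 3 then shows that
$$u_t\to\phi\circ\sigma\quad\text{strongly in }L^2.\tag{3.7}$$

## 4 Proof of Theorem 2

In view of (3.6), part (a) amounts to the Hölder continuity of $\sigma$. We start by approximating $\omega_t$ by algebraic metrics of bounded degree. This is Demailly's approximation, used in this setting in [L4]. Let $h_t=h_{FS}e^{-u_t/\epsilon}$, a metric on $L$ with curvature $\omega_t/\epsilon$.

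**Lemma 4.** *For $k>n+1$, let $\rho=\sum|s_a|^2_{h_t^k}$, where $(s_a)$ is an $L^2(\mu_t)$-orthonormal basis of $H^0(X_t,L^k)$. Then $w=\frac\epsilon k\log\rho$ satisfies $\limsup_{t\to0}\|w\|_{L^\infty}\le C/k$.*

*Proof.* If $s$ has unit norm, then $\psi=\frac\epsilon k\log|s|^2$ satisfies $\Delta\psi\ge-2n$. By Jensen's inequality and the heat kernel bound,
$$\psi\le e^{\epsilon\Delta}\psi+2n\epsilon\le\tfrac\epsilon k\log(C\epsilon^{-n})+2n\epsilon.$$
This gives the upper bound.

For the lower bound, fix $y\in X_t$. On a $\zeta$-ball of fixed radius about $y$, the Ohsawa-Takegoshi theorem gives a local section $s'$ with $|s'(y)|_{h_t^k}=1$ and $\int|s'|^2_{h_t^k}\,dV_{\gamma_t}\le C$. Let $\chi$ be a cut-off function on this ball.

Let $d_y\le1$ be the chordal distance from $y$ in $\mathbb P^N$. The singular metric $h_t^{k-n-1}h_{FS}^{n+1}d_y^{-2n}$ has curvature at least $\omega_{FS}$. On the support of $\bar\partial\chi$ we have $d_y\ge c|t|$ and $|\bar\partial\chi|_{\omega_{FS}}\le C/|t|$. Also $|\log(h_t/h_{FS})|\le C/\epsilon$ by (A2).

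Hörmander's estimate for $(n,1)$-forms therefore solves $\bar\partial(s''\Omega_t)=\bar\partial(\chi s'\Omega_t)$ with $s''(y)=0$ and $\|s''\|_{L^2}^2\le e^{C/\epsilon}$. Here $C$ is independent of $k$. The holomorphic section $\chi s'-s''$ shows that $\rho(y)\ge e^{-C/\epsilon}$. ∎

Let $J$ be the complex structure and $\{f,g\}=\langle J\nabla f,\nabla g\rangle$ the Poisson bracket. A *test family* is a family of smooth functions $f=f_t$ with $|f|+|\nabla f|+|\Delta f|$ uniformly bounded. By the Bochner formula, $\nabla^2f$ is then bounded in $L^2$.

Let $\mathcal A$ be the algebra of families bounded in $L^\infty\cap W^{1,2}$. If $a\in\mathcal A$ and $s>0$ is fixed, then $e^{s\Delta}a$ is a test family, and
$$\|a-e^{s\Delta}a\|_{L^2}\le C\sqrt s.\tag{4.1}$$

**Lemma 5.** *If $f,g$ are test families and $a,a'\in\mathcal A$, then as $t\to0$,*
$$\|\{f,g\}\|_{L^2}\to0,\qquad\int a'\{f,a\}\,d\mu_t\to0.$$

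*Proof.* We first show that, for smooth $1$-Lipschitz functions $f_1,f_2,f_3$,
$$V_t^{-1}\int f_1\,df_2\wedge df_3\wedge\omega_t^{n-1}\to0.\tag{4.2}$$
Let $\omega'=\omega_t+i\partial\bar\partial w$, with $w$ as in Lemma 4. This form is $\epsilon/k$ times a Fubini-Study form. By Crofton's formula, $\omega'^{\,n-1}$ is $(2\pi\epsilon/k)^{n-1}$ times an average of smooth curves $\Sigma$, cut out by $n-1$ sections of $L^k$.

Each $\Sigma$ has $\omega_t$-area $C_k\epsilon$. Apply the isoperimetric inequality [F, 4.2.10] to the integral cycle $(f_1,f_2,f_3)_*[\Sigma]$ in $\mathbb R^3$. It gives
$$\Big|\int_\Sigma f_1\,df_2\wedge df_3\Big|\le C_k\,\epsilon^{3/2}.$$
Since $V_t=c\,\epsilon^n$, the expression in (4.2) with $\omega'$ in place of $\omega_t$ is at most $C_k\sqrt\epsilon$ in absolute value.

Next, write $\omega'^{\,n-1}-\omega_t^{n-1}=i\partial\bar\partial w\wedge T$, where $T=\sum_{a=0}^{n-2}\omega_t^a\wedge\omega'^{\,n-2-a}$. We integrate by parts once, and use Cauchy-Schwarz together with $i\partial f_b\wedge\bar\partial f_b\le\omega_t$. This gives
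$$\Big|\int f_1\,df_2\wedge df_3\wedge i\partial\bar\partial w\wedge T\Big|\le C\Big(\int\omega_t^2\wedge T\Big)^{1/2}\Big(\int i\partial w\wedge\bar\partial w\wedge\omega_t\wedge T\Big)^{1/2}\le CV_t\|w\|_{L^\infty}^{1/2}.$$
Letting $t\to0$ and then $k\to\infty$ proves (4.2). Equivalently, $\int f_1\{f_2,f_3\}\,d\mu_t\to0$.

Now $Q=\{f,g\}$ belongs to $\mathcal A$, and (4.2) gives $\int Q\,e^{s\Delta}Q\,d\mu_t\to0$ for each $s>0$. By (4.1), $Q\to0$ in $L^2$.

Finally, $J\nabla f$ is divergence free. Hence
$$\int a'\{f,a\}\,d\mu_t=-\int a\{f,e^{s\Delta}a'\}\,d\mu_t+O(\sqrt s),$$
and the second assertion follows from the first. ∎

From now on $m=n$. Each $n$-dimensional face of $\mathrm{Sk}$ corresponds to a point of $X_0$ with a chart in which $z_0\cdots z_n=t$. We choose the Hermitian metrics so that $|S_i|=|z_i|$ near these points.

Put $w_a=-2\epsilon\log z_a$ for $1\le a\le n$, so that $x_t^a=\operatorname{Re}w_a$, and write $\omega_t=\frac i2\sum H_{a\bar b}\,dw_a\wedge d\bar w_b$. By (A3) and the equation $\omega_t^n=V_t\mu_t$,
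$$\det H\to c>0,\qquad H^{-1}=\big(\langle\nabla x^a_t,\nabla x^b_t\rangle\pm i\{x^a_t,x^b_t\}\big).\tag{4.3}$$
The convergence is uniform on the region where $x^0_t,\dots,x^n_t\ge\delta$. For small $\delta$, these regions together carry almost all of $\mu_t$.

Near these points of $X_0$, let $P$ be the orthogonal projection of $TX_t$ onto the real span of $\nabla x_t^1,\dots,\nabla x_t^n$. Elsewhere, let $P$ be any measurable orthogonal projection of rank $n$.

The next lemma says that the collapsing directions are, in a weak sense, Lagrangian and minimal. Its proof imitates the classical relation between the mean curvature of a Lagrangian submanifold and its phase.

**Lemma 6.** *If $f$ is a test family and $a\in\mathcal A$, then*
$$\|\nabla f-P\nabla f\|_{L^2}+\|PJ\nabla f\|_{L^2}\to0,\qquad\int a\,\big(\Delta f-\langle P,\nabla^2f\rangle\big)\,d\mu_t\to0.$$

Since the families are arbitrary, the convergence is uniform over all $f$ and $a$ with given bounds.

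*Proof.* Put $f_b=e^{s\Delta}x^b_t$ and $v=x^b_t-f_b$. By (3.1), $\|\Delta v\|_{L^1}\le C$ and $\|v\|_{L^1}\le Cs$. As in [BM], we test $\Delta v$ against the truncation of $v$ at the levels $\pm\sqrt s$. This gives $\int_{\{|v|<\sqrt s\}}|\nabla v|^2d\mu_t\le C\sqrt s$, and hence
$$\mu_t\{|\nabla x^b_t-\nabla f_b|>\eta\}\le C(1+\eta^{-2})\sqrt s.\tag{4.4}$$
By (4.4) and Lemma 5, the brackets $\{f,x^b_t\}$ and $\{x^b_t,x^c_t\}$ tend to zero in measure.

By (3.1) and (4.3), outside a set of arbitrarily small measure the vectors $\nabla x^b_t,J\nabla x^b_t$ form a basis whose Gram matrix is bounded above and below. It follows that $PJ\nabla f\to0$ and $P+JPJ^{-1}\to\mathrm{Id}$ in measure. These quantities are bounded, so the first assertion follows.

For the second, write $q\sim0$ if $\int aq\,d\mu_t\to0$ for all $a\in\mathcal A$. This property is preserved under multiplication by elements of $\mathcal A$. By Lemma 5, it holds for the derivative of any element of $\mathcal A$ along $J\nabla f$ or $J\nabla f_b$.

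Fix a face and fix $s$. Put
$$e_b=\nabla f_b,\qquad M_{bc}=\langle e_b,e_c\rangle,\qquad W=\hat\Omega(e_1,\dots,e_n),$$
where $\hat\Omega$ is the multiple of $\Omega_t$ having modulus one on unitary frames. Since $\hat\Omega$ is parallel, $M_{bc}$ and $W$ belong to $\mathcal A$. Also $\det M\ge|W|^2$.

Let $\kappa\in\mathcal A$ be supported where $|W|$ is bounded below by a positive constant. There the $e_b$ form a complex basis. Differentiating $W$ along $J\nabla f$, and expanding $\nabla_{J\nabla f}e_b$ in this basis, we find
$$\operatorname{Im}\frac{\{f,W\}}W=\sum M^{bc}\,\nabla^2f_b(J\nabla f,Je_c)+O\Big(\sum|\{f_b,f_c\}|\cdot\sum|\nabla^2f_b|\Big).$$
The error tends to zero in $L^1$ by Lemma 5. So $\kappa\sum M^{bc}\nabla^2f_b(J\nabla f,Je_c)\sim0$. Differentiating $\{f,f_b\}\in\mathcal A$ along $Je_c$ gives
$$\nabla^2f_b(J\nabla f,Je_c)-\nabla^2f(Je_b,Je_c)\sim0.$$
Therefore
$$\kappa\,\langle\Pi,\nabla^2f\rangle\sim0,\tag{4.5}$$
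where $\Pi=\sum M^{bc}Je_b\otimes Je_c$ is the orthogonal projection onto the span of the $Je_b$.

Take $\kappa$ to be the product of a cut-off function of $x_t$, supported over the open face, and a cut-off function of $|W|^2$. By (4.3), (4.4) and the first part, we can choose the cut-offs, and then $s$, so that the sum of the tensors $\kappa\Pi$ over all faces is as close as we like to $\mathrm{Id}-P$ in $L^2$, for all small $t$. The $L^2$ bound on $\nabla^2f$ does not depend on these choices. So (4.5) gives $\langle\mathrm{Id}-P,\nabla^2f\rangle\sim0$. ∎

We fix a sequence $X_j\to Z$ as in Section 3.

**Lemma 7.** *$Z$ is an $\mathrm{RCD}(0,n)$ space, and $\mathfrak m=c\,\mathcal H^n$.*

*Proof.* Let $f$ and $a>0$ be finite linear combinations of eigenfunctions of $Z$, and let $f_j,a_j$ be the corresponding combinations on $X_j$. Since $|P|^2=n$, the Bochner formula gives
$$\int\Big(\tfrac12\Delta a_j|\nabla f_j|^2-a_j\langle\nabla f_j,\nabla\Delta f_j\rangle\Big)=\int a_j|\nabla^2f_j|^2\ge\frac1n\int a_j\Big(2\Delta f_j\langle P,\nabla^2f_j\rangle-(\Delta f_j)^2\Big).$$
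By Lemma 6 we obtain in the limit
$$\int\Big(\tfrac12\Delta a\,|\nabla f|^2-a\langle\nabla f,\nabla\Delta f\rangle\Big)d\mathfrak m\ge\frac1n\int a(\Delta f)^2d\mathfrak m.$$
This extends to all $f$ with $\Delta f\in W^{1,2}$ and all bounded $a\ge0$ with bounded Laplacian: replace $a$ by $e^{s\Delta}a+s$, truncate the eigenfunction expansions, and let $s\to0$. It is the Bochner inequality with dimension $n$, which implies RCD$(0,n)$ by [EKS].

For small $s$, the functions $f_1,\dots,f_n$ in the proof of Lemma 6 satisfy $\det M\ge c$ on a set of measure at least $c$. Their limits have linearly independent gradients on a set of positive measure. So the essential dimension of $Z$ is $n$. By Honda's theorem [H], a compact RCD$(0,n)$ space of essential dimension $n$ has $\mathfrak m=c\,\mathcal H^n$. ∎

By the Bishop and Bishop-Gromov inequalities [DG2], the ratio $\mathsf v_z(r)=r^{-n}\mathfrak m(B_r(z))$ is non-increasing, and lies between two uniform positive constants for $r\le1$. Call a scale $r\le\delta$ *$\delta$-good* at $z$ if
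$$\mathsf v_z(r/\delta)\ge(1-\delta)\,\mathsf v_z(\delta r).$$
In a fixed geometric sequence of scales tending to zero, the number that are not $\delta$-good at $z$ is bounded independently of $z$.

For a smooth function $h$ on $X_t$ with $\omega_t+i\partial\bar\partial h\ge0$, and a ball $B_r=B_r(y)$, put
$$\Theta(r)=r^2+\frac1{\mu_t(B_r)}\int_{B_r}|h-h_{B_r}|\,d\mu_t,\qquad\Lambda(r)=\frac{r^2}{\mu_t(B_r)}\int_{B_r}(\Delta h+2n)\,d\mu_t,$$
where $h_{B_r}$ is the mean of $h$ on $B_r$. The next lemma is a real analogue of Lelong's monotonicity formula, with a gain of one power of the radius. The Hessian estimate in its proof is modelled on [CC].

**Lemma 8.** *There is $C_0=C_0(n)$ with the following property. For each $\vartheta\in(0,\frac1{10})$ there is $\delta>0$ such that, if $r$ is $\delta$-good at $z$ and $y_j\to z$, then for all large $j$ and all $h$ as above on $X_j$, the balls centered at $y_j$ satisfy*
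$$\Lambda(\vartheta r)\le C_0\,\vartheta\,\Theta(r).$$

*Proof.* Suppose this fails for some $\vartheta$, with $\delta=1/l$, points $z_l$ and scales $r_l$. For each $l$ there are counterexamples on infinitely many $X_j$. Choose one with $j=j(l)$ very large. Rescale distances by $1/r_l$, and normalize the measure so that the unit ball has mass one. Call the result $(Y_l,\mathfrak n_l)$.

We can choose $j(l)$ so large that the conclusions of Lemma 6 hold on $Y_l$ as $l\to\infty$, for $f$ with $|f|+|\nabla f|+|\Delta f|$ bounded and $a$ with $|a|+|\nabla a|$ bounded. We can also arrange that $Y_l$ has the same pointed limit $(Y,\mathfrak n)$ as the rescalings of $Z$, along a subsequence.

The space $Y$ is RCD$(0,n)$, and $\mathfrak n(B_R)=R^n$ for all $R$. By the equality case of the Laplacian comparison [DG1], the distance $r$ from the base point satisfies $\Delta(r^2/2)=n$.

Let $b$ be a compactly supported smooth function of $r^2$, equal to $r^2/2$ on $B_2$. Approximate $b-\Delta b$ by uniformly Lipschitz smooth functions on $Y_l$, supported in a fixed ball, and apply $(1-\Delta)^{-1}$. We obtain functions $b_l$ with $|b_l|+|\nabla b_l|+|\Delta b_l|\le C$. By (A6), on $B_1$ we have
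$$b_l\to r^2/2\ \text{ and }\ \Delta b_l\to n\ \text{ uniformly},\qquad|\nabla b_l|^2-2b_l\to0\ \text{ in }L^2.$$
Let $\chi=\chi(b_l)\ge0$ be a cut-off function on $B_1$, equal to one on $B_{3/4}$. The Bochner formula gives
$$\int\chi|\nabla^2b_l|^2\to\frac12\int r^2\Delta\chi\,d\mathfrak n=n\int\chi\,d\mathfrak n.$$
By Lemma 6, $\int\chi\langle P,\nabla^2b_l\rangle$ has the same limit. Hence $\int\chi|\nabla^2b_l-P|^2\to0$. Put $V=\nabla b_l$. The first part of Lemma 6 now yields
$$\nabla_VV-V\to0,\qquad\nabla_{JV}V\to0\qquad\text{in }L^2(B_{3/4}).\tag{4.6}$$

Let $\tilde h_l=(h-h_{B_{r_l}})/\Theta(r_l)$ be the normalized counterexample. It is psh with respect to the Kähler form of $Y_l$, and $\int_{B_1}|\tilde h_l|\le1$. By the mean value and weak Harnack inequalities, on $B_{3/4}$ it is bounded above and bounded in $L^q$ for some $q>1$.

Let $h_l$ be a regularized maximum of $\tilde h_l$ and $-K$, where $K=K(\vartheta)$ is so large that
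$$\|h_l-\tilde h_l\|_{L^1(B_{3/4})}\le\vartheta^{n+1}.\tag{4.7}$$
By the Caccioppoli inequality, $\nabla h_l$ is bounded in $L^2(B_{2/3})$. The positive measures $\nu_l=(\Delta h_l+2n)\mathfrak n_l$ have mass at most $C(n)$ on $B_{2/3}$, independently of $K$, since $\|h_l\|_{L^1(B_1)}\le2$. Let $\nu$ be a weak limit.

Let $\eta\ge0$ be smooth with compact support in $(0,1/8)$, and regard $\eta=\eta(b_l)$ as a function on $B_1$. Plurisubharmonicity gives
$$\int\eta\,\big(\nabla^2h_l(V,V)+\nabla^2h_l(JV,JV)+2|V|^2\big)\ge0.$$
We integrate by parts, using $\operatorname{div}(\eta JV)=0$, and obtain
$$\int\Big\langle\big(\eta'|V|^2+\eta\Delta b_l\big)V+\eta\nabla_VV+\eta J\nabla_{JV}V,\ \nabla h_l\Big\rangle\le2\int\eta|V|^2.$$
Put $\beta(s)=2s\eta'(s)+(n+1)\eta(s)$. By (4.6), the left side equals
$$\int\beta(b_l)\langle\nabla b_l,\nabla h_l\rangle+o(1)=\int\Big(\int_{b_l}^\infty\beta\Big)\Delta h_l+o(1).$$
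Set $\psi(\rho)=\rho^{n+1}\eta(\rho^2/2)$, so that $\psi'(\rho)=\rho^n\beta(\rho^2/2)$. In the limit the inequality reads
$$\int\psi'(\rho)\,\rho^{1-n}\big(\nu(B_\rho)-2n\rho^n\big)\,d\rho\le2n\int\psi\,d\rho,$$
that is, $\int\psi'\rho^{1-n}\nu(B_\rho)\,d\rho\le0$. Thus $\rho^{1-n}\nu(B_\rho)$ is non-decreasing on $(0,1/2)$. In particular $\nu(B_{3\vartheta})\le C(n)\vartheta^{n-1}$.

Take a cut-off function equal to one on $B_\vartheta$, supported in $B_{2\vartheta}$, with Laplacian $O(\vartheta^{-2})$. Together with (4.7), it gives
$$\limsup_{l\to\infty}\int_{B_\vartheta}(\Delta\tilde h_l+2n)\,d\mathfrak n_l\le C(n)\vartheta^{n-1}.$$
Since $\mathfrak n_l(B_\vartheta)\to\vartheta^n$, we find $\limsup\Lambda(\vartheta r_l)/\Theta(r_l)\le C(n)\vartheta$. This is a contradiction if $C_0>C(n)$. ∎

**Lemma 9.** *Let $h_j$ be uniformly bounded smooth functions on $X_j$ with $\omega_{t_j}+i\partial\bar\partial h_j\ge0$. Then a subsequence converges strongly in $L^2$ to a function which is $\alpha$-Hölder continuous on $Z$ for every $\alpha<1$.*

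*Proof.* Since $\Delta h_j\ge-2n$, the sequence is bounded in $W^{1,2}$, so a subsequence converges.

For small $r$, the difference between $h_j$ and its harmonic replacement on $B_r$ has mean absolute value at most $C(\Lambda(r)+r^2)$. The Cheng-Yau gradient estimate therefore gives, for $\theta<1/10$,
$$\Theta(\theta r)\le C\theta\,\Theta(r)+C_\theta\big(\Lambda(r)+r^2\big).$$
Fix $\theta$ with $C\theta\le\theta^\alpha/2$. Let $y_j\to z$, and put $A_l=\theta^{-l\alpha}\Theta(\theta^l)$. Apply Lemma 8 with $\vartheta=\theta^k$. If $\theta^{l-k}$ is good at $z$, then for large $j$,
$$A_{l+1}\le\tfrac12A_l+C_\theta'\,\theta^{k(1-\alpha)}A_{l-k}.$$
Fix $k$ so that the last coefficient is at most $1/2$.

At every scale, volume doubling gives $A_{l+1}\le C_\theta A_l$. The number of bad scales is bounded independently of $z$. Hence there is a constant $C$, independent of $z$ and $l$, such that $A_l\le C$ for all $j$ large depending on $z$ and $l$.

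The limit function thus has mean oscillation at most $Cr^\alpha$ on every ball of radius $r$. By Campanato's criterion it is $\alpha$-Hölder continuous. ∎

It remains to deduce the three parts of Theorem 2.

**Parts (a) and (b).** For small $c>0$, Lemma 9 applies to $-u_t$ and to $c\,x_t^i-u_t$. So $\sigma$ is $\alpha$-Hölder continuous for every $\alpha<1$. Both $\mathfrak m$ and $\mu_0$ have full support, so the first two identities in (3.6) hold everywhere. This proves (a). Part (b) is then Lemma 7.

**Part (c).** We identify $Z$ with $\mathrm{Sk}$ and work on an open $n$-dimensional face. Put $g^{ab}=\langle\nabla x^a,\nabla x^b\rangle$ on $Z$.

By (4.4) and (A6), $\langle\nabla x^a_t,\nabla x^b_t\rangle\to g^{ab}$ in measure. The brackets $\{x_t^a,x_t^b\}$ tend to zero in measure. By (4.3), $H$ therefore converges in measure to $g=(g^{ab})^{-1}$, and $\det g=c$.

Locally $H=2\big(\partial_{w_a}\partial_{\bar w_b}\Phi\big)$ with $\Phi=u_t+O(\epsilon)$. Integrate this identity against a non-negative test function of $x$, with respect to the flat measure, and integrate by parts. By (3.7) and Fatou's lemma,
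$$2g\le D^2\phi\quad\text{a.e.}\tag{4.8}$$
It thus suffices to show that $g^{ab}\phi_{ab}\le2n$ a.e.

Let $v$ be an ample model function. Then $\Delta(u_t-v_t)\le2n$. By (A3) and (3.7), $\Delta(\phi-v)\le2n$ weakly on $Z$. Let $\varrho$ be a weak limit of the measures $\sum_a|\Delta x^a_t|\,\mu_t$. It is finite by (3.1), and $|\Delta x^a|\le\varrho$ on $Z$.

Suppose that on an open set $v$ is affine and $|D(\phi-v)|\le\eta$. Let $\psi$ be a mollification of the convex function $\phi-v$ there. The chain rule gives
$$\Delta\psi\ge g^{ab}\psi_{ab}\,\mu_0-n\eta\varrho.$$
Remove the mollification by Fatou's lemma, and take absolutely continuous parts. We get
$$g^{ab}\phi_{ab}\le2n+n\eta\,\frac{d\varrho}{d\mu_0}\quad\text{a.e. on this open set.}$$

Now take ample model functions $v_k\to\phi$. At almost every point $x$, the function $\phi$ is differentiable and every $v_k$ is affine near $x$. By convexity $Dv_k(x)\to D\phi(x)$. So for each $\eta>0$, open sets as above cover almost all of the face. Letting $\eta\to0$ gives $g^{ab}\phi_{ab}\le2n$ a.e. Hence equality holds in (4.8), and Theorem 2 is proved. ∎
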